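\documentclass{elsarticle}

\usepackage[top=3cm,bottom=3cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{stmt}[theorem]{}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Ga}{\mathbf{G}_a}
\newcommand{\lieg}{\mathfrak{g}}
\newcommand{\lieh}{\mathfrak{h}}

\begin{document}

\title{The good-filtration subgroups of reductive algebraic groups}
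\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H\subset G$ be connected reductive groups over an algebraically closed
field of characteristic $p>0$. The subgroup $H$ is a \emph{good filtration
subgroup} if restriction to $H$ preserves modules with a good filtration.
Hague and McNinch proved this for the optimal $\SL_2$-subgroups of classical
groups.

We determine all good filtration subgroups, in every characteristic. The
necessary and sufficient condition is that each weighted Dynkin diagram of $H$
whose weights on $\Lie(H)$ are less than $2p$ should also have weights less
than $2p$ on $\Lie(G)$. It follows that in good characteristic a non-trivial
homomorphism $\SL_2\to G$ preserves good filtrations exactly when it is
optimal. We also deduce that the connected centralizer of any $G$-completely
reducible subgroup is a good filtration subgroup, and we find the exact set of
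primes for which a given subsystem subgroup is one.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix an algebraically closed field $k$ of characteristic $p>0$, and let
$H\subset G$ be connected reductive groups over $k$. A \emph{good filtration}
of a $G$-module is an exhaustive filtration with induced modules
$\nabla_G(\eta)$ as its layers. If every $G$-module with a good filtration
also has one as an $H$-module, then $H$ is called a \emph{good filtration
subgroup} and $(G,H)$ a \emph{Donkin pair}. The condition makes sense for any
homomorphism $\phi:H\to G$, and when it holds we say that $\phi$ is
\emph{Donkin}.

The basic examples are the Levi subgroups of $G$ and the diagonal in
$G\times G$; they go back to Wang, Donkin \cite{donkin} and Mathieu
\cite{mathieu}. Brundan \cite{brundan} and van der Kallen \cite{vdK} added,
among others, the centralizers of involutions in odd characteristic.

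Hague and McNinch \cite[Theorem 4.1.2]{HM} proved that the optimal
$\SL_2$-subgroups of a classical group are good filtration subgroups. For spin
groups they needed a lower bound on $p$ that is quadratic in the rank. For
exceptional groups they treated distinguished subgroups by computer, and the
remaining ones under the assumptions $p\ge 11$ ($F_4$, $E_6$), $p\ge 17$
($E_7$) and $p\ge 23$ ($E_8$). They also gave sufficient conditions for
subsystem subgroups. Since then, Achar and Hardesty \cite{AH} have shown that
reductive parts of nilpotent centralizers give Donkin pairs in good
characteristic, and Fargues and Scholze \cite[\S VIII.5]{FS} have done the
same for the fixed points of a finite solvable group of order prime to $p$.
Restriction of tilting modules to a principal $\SL_2$ is also used in the
theory of Verlinde categories; see \cite{newton} and the references there.

In this paper we determine all Donkin homomorphisms. For a cocharacter
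$\lambda$ of $G$, let $\hgt_G(\lambda)$ be its largest weight on $\Lie(G)$.
Call $\lambda$ a \emph{Dynkin cocharacter} if it is given by the weighted
Dynkin diagram of a complex nilpotent orbit. Our main result, Theorem
\ref{main}, says that $\phi:H\to G$ is Donkin if and only if
\begin{equation}
\label{crit}\tag{$\dagger$}
\hgt_G(\phi\lambda)<2p\quad\text{for every Dynkin cocharacter $\lambda$ of $H$
with }\hgt_H(\lambda)<2p .
\end{equation}
There is no restriction on $p$, $G$ or $H$. The condition is a finite list of
inequalities, and it depends only on the restriction of $\phi$ to a maximal
torus. The proof does not go case by case.

In \S\ref{sec:prelim} we collect preliminaries. Among them is the fact
(\ref{doubling}) that a failure of good filtrations produces cohomology in
arbitrarily high degree; the argument is adapted from Mazorchuk and Ovsienko
\cite{MO}. In \S\ref{sec:orderp} we show that a unipotent subgroup scheme of
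order $p$ has an optimal cocharacter of height less than $2p$, and we extend
such a subgroup to a curve. This is a version, valid for all $p$, of the
saturation process of Serre \cite{serre} and Seitz \cite{seitz}; for
infinitesimal subgroups compare \cite{BDP}. In \S\ref{sec:cohomology} we use
these curves to show that, under \eqref{crit}, the $H$-cohomology of the
induced $G$-modules vanishes above a fixed degree. Here we detect nilpotence
on stabilizers, in the manner of Quillen \cite{quillen}, and then apply the
finite generation theorem of Touz\'e and van der Kallen \cite{TvdK}.

The main theorem and its consequences are in \S\ref{sec:main}. Theorem
\ref{sl2} proves the result of Hague and McNinch for every reductive group in
good characteristic, together with its converse, and gives the corresponding
statement for bad primes. Theorem \ref{principal} reduces \eqref{crit} to one
inequality when $p$ is at least the Coxeter number of $H$. Theorem
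\ref{centralizers} treats centralizers of completely reducible subgroups, and
removes the solvability hypothesis from the result of Fargues and Scholze.
Theorem \ref{subsystem} settles the case of subsystem subgroups.

\section{Preliminaries}
\label{sec:prelim}

Reductive groups are connected, and modules are rational. We write $\lieg$
and $\lieh$ for the Lie algebras of the reductive groups $G$ and $H$. Until
the end of \S\ref{sec:cohomology}, stabilizers, centralizers and intersections
are taken scheme-theoretically.

\subsection{Cocharacters}
\label{cochar}

A \emph{rational cocharacter} of $G$ is an element $\lambda$ of
$X_*(T)\otimes\Q$ for some maximal torus $T$. For a $G$-module $V$, let
$V_i(\lambda)$ be the subspace of $\lambda$-weight $i$, and let
$V_{\ge i}(\lambda)$ be the sum of the $V_j(\lambda)$ with $j\ge i$. Write
$P(\lambda)=G_{\ge0}(\lambda)$ for the parabolic subgroup with Lie algebra
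$\lieg_{\ge0}(\lambda)$. For $i>0$ let $G_{\ge i}(\lambda)$ be the subgroup
generated by the root groups $U_\beta$ with $\langle\beta,\lambda\rangle\ge i$.
It is the product of these root groups in any order, and we denote the
resulting coordinates by $x_\beta$. We use the following standard facts.
\begin{enumerate}[(i)]
\item The group $G_{\ge i}(\lambda)$ is normal in $P(\lambda)$, so it does not
change when $\lambda$ is conjugated by $P(\lambda)$. Commutators of
$G_{\ge i}(\lambda)$ with $G_{\ge j}(\lambda)$ lie in $G_{\ge i+j}(\lambda)$.
\item Any two parabolic subgroups share a maximal torus. Thus, given $\lambda$
and $\nu$, we can move both into one torus by conjugating $\lambda$ within
$P(\lambda)$ and $\nu$ within $P(\nu)$.
\item If $G$ is a closed subgroup of $\GL(V)$ and $\lambda$ is a cocharacter,
then as schemes $P(\lambda)=G\cap\End(V)_{\ge0}(\lambda)$ and
$G_{\ge i}(\lambda)=G\cap(1+\End(V)_{\ge i}(\lambda))$ for integers $i\ge1$.
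\end{enumerate}
For $P(\lambda)$ and $G_{\ge1}(\lambda)$, fact (iii) follows from
\cite[Prop.~2.1.8]{CGP}. For larger $i$, consider the non-zero coordinates
$x_\beta$ of least weight and use that $\lieg\to\End(V)$ is injective.

Fix a positive definite rational form $(\ ,\ )$ on $X_*(T)\otimes\Q$ that is
invariant under the Weyl group. It gives each rational cocharacter a length
$|\lambda|$. Define $\nu^\flat\in X^*(T)\otimes\Q$ by
$\langle\nu^\flat,\lambda\rangle=(\nu,\lambda)$. For a root $\alpha$ we have
$(\nu,\alpha^\vee)=\frac12\langle\alpha,\nu\rangle|\alpha^\vee|^2$, so
$\nu^\flat$ is dominant when $\nu$ is.

\begin{definition}
The \emph{height} $\hgt_G(\lambda)$ of a cocharacter is its largest weight on
$\lieg$. Let $G_\C$ be the complex group with the root datum of $G$, and
identify conjugacy classes of cocharacters of $G$ and of $G_\C$. A cocharacter
of $G$ is \emph{Dynkin} if it corresponds to the restriction of a homomorphism
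$\SL_2(\C)\to G_\C$ to the diagonal torus.
\end{definition}

A dominant Dynkin cocharacter lies in the coroot lattice and takes the values
$0$, $1$ or $2$ on the simple roots. Each Dynkin cocharacter $\lambda$ is
conjugate to $-\lambda$. The sum $2\rho^\vee$ of the positive coroots is
Dynkin. Condition \eqref{crit} is unaffected by central isogenies and by
extension of the base field.

\subsection{Modules with a good filtration}

We refer to \cite[II.4 and II.E]{JRAG} for good filtrations, Weyl filtrations
and tilting modules. Good filtrations pass to extensions, to direct summands,
and to cokernels of injections between modules that have them. By
\cite{mathieu} they also pass to tensor products. To see that
$\phi:H\to G$ is Donkin it suffices to consider the modules $\nabla_G(\eta)$.

Let $\sigma$ be a Chevalley involution of $H$, that is, an involution which
inverts a maximal torus \cite[II.1.16]{JRAG}. Write $M^\sigma$ for the twist
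of an $H$-module $M$ by $\sigma$, and put $M^\tau=(M^\sigma)^*$. The duality
$\tau$ fixes every tilting module up to isomorphism. The central step of the
next proof is the argument of Mazorchuk and Ovsienko \cite{MO}.

\begin{stmt}
\label{doubling}
Let $\mathcal C$ be a class of finite dimensional $H$-modules such that
$M\in\mathcal C$ implies $M^\sigma\otimes M\in\mathcal C$. Suppose there is an
$N$ with $H^n(H,M)=0$ for all $M\in\mathcal C$ and all $n\ge N$. Then every
module in $\mathcal C$ has a good filtration.
\end{stmt}

\begin{proof}
Tilting modules have no higher extensions with one another. Hence the homotopy
category of bounded complexes of tilting modules embeds fully faithfully in
the derived category of $H$-modules. By induction on the highest weight its
image contains the simple modules, and so all finite dimensional modules.

Call a map of tilting modules \emph{radical} if none of its components between
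indecomposable summands is an isomorphism. Radical maps form an ideal. For
each $M\ne0$ choose a bounded complex $C$ of tilting modules representing $M$.
After splitting off contractible summands we may assume that its differentials
are radical. Let $d(M)$ be the largest $d$ with $C^d\neq0$. If $d(M)\le0$,
then $C$ is a finite left resolution of $M$ by tilting modules, and $M$ has a
good filtration. Also, $H^n(H,M)\ne0$ implies $d(M)\ge n$, since this group
consists of homotopy classes of maps $k\to C[n]$.

Let $d=d(M)$. The complex $C^\tau$ represents $M^\tau$ and lies in degrees
$\ge-d$, while $C[2d]$ lies in degrees $\le-d$. An isomorphism
$(C^d)^\tau\to C^d$ is therefore a chain map $C^\tau\to C[2d]$. It is not
null-homotopic, because the components of a null-homotopic map are radical.
Thus
\[
H^{2d}(H,M^\sigma\otimes M)=\Ext^{2d}_H(M^\tau,M)\ne0,
\qquad\text{and so}\qquad d(M^\sigma\otimes M)\ge2d .
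\]
If some $M\in\mathcal C$ had $d(M)\ge1$, iteration would give modules in
$\mathcal C$ with cohomology in arbitrarily high degree.
\end{proof}

\subsection{The algebra of induced modules}

Let $U_G$ be the unipotent radical of a Borel subgroup of $G$. The algebra
\[
R_G=k[G/U_G]=\bigoplus_{\eta\ \mathrm{dominant}}\nabla_G(\eta)
\]
is a finitely generated domain, graded by the dominant weights
\cite{grosshans}. Put $Y_G=\Spec R_G$. For $y\in Y_G(k)$ let
$y_\eta\in\nabla_G(\eta)^*$ be evaluation at $y$. Let
$C_\eta\subset\nabla_G(\eta)^*$ consist of $0$ and of the vectors that have
extremal weight for some maximal torus.

\begin{stmt}
\label{cone}
\begin{enumerate}[(a)]
\item The set $C_\eta$ is closed, and $y_\eta\in C_\eta$ for all
$y\in Y_G(k)$.
\item For $0\ne v\in C_\eta$, the stabilizer of the line $kv$ is a smooth
parabolic subgroup. If $T$ is a maximal torus in it and $v$ has $T$-weight
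$\nu^\flat$, then this subgroup is $P(\nu)$.
\item Let $\psi:\Gamma\to G$ be a homomorphism from a unipotent group scheme.
Then $\Gamma$ fixes $y$ if and only if $\psi$ factors through the stabilizer
of $ky_\eta$ whenever $y_\eta\ne0$.
\end{enumerate}
\end{stmt}

\begin{proof}
The weight $\eta$ defines an ample line bundle on a partial flag variety, with
space of sections $\nabla_G(\eta)$. This bundle is very ample
\cite[II.8.5]{JRAG}, and $C_\eta$ is the affine cone over the resulting
embedding. This gives (b) and the closedness of $C_\eta$. The condition
$y_\eta\in C_\eta$ holds on the dense subset $G/U_G$, hence everywhere. Part
(c) holds because $\Gamma$ has no non-trivial characters.
\end{proof}

\subsection{Minimal cocharacters}

Here an element of $\lieg$ is \emph{nilpotent} if it lies in a conjugate of
$\Lie(U_G)$. A rational cocharacter $\lambda$ is \emph{minimal} for a
nilpotent element $X$ if it has least length among those with
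$X\in\lieg_{\ge2}(\lambda)$. For a unipotent element $u$ we make the same
definition with the condition $u\in G_{\ge2}(\lambda)$. For $X\ne0$ and
$u\ne1$ these are the optimal cocharacters of Kempf and Rousseau, suitably
scaled. We keep the word ``optimal'' for homomorphisms from $\SL_2$.
Minimality does not depend on the choice of the form; see \cite[\S2]{CP}.

\begin{stmt}[Kempf \cite{kempf}]
\label{kempf}
The minimal cocharacters for a nilpotent element $X$ all define the same
parabolic subgroup $P$. They are conjugate under $P$, and each maximal torus
of $P$ contains exactly one of them. Hence $\mu\mapsto C_G(\mu)$ is a
bijection from these cocharacters to the Levi factors of $P$.
\end{stmt}

The next result is the identification of the Hesselink strata of $G$ and
$\lieg$ with Lusztig's pieces. It holds in every characteristic.

\begin{stmt}[Clarke--Premet \cite{CP}]
\label{CP}
The minimal cocharacters for any unipotent element of $G$, and for any
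nilpotent element of $\lieg$, are Dynkin cocharacters. Every Dynkin
cocharacter is minimal for some nilpotent element of $\lieg$.
\end{stmt}

We also need a form of the criterion of Kirwan and Ness.

\begin{stmt}
\label{KN}
Let $\lambda$ be a cocharacter, let $X\in\lieg_{\ge2}(\lambda)$, and let $X_2$
be the component of $X$ of weight $2$. Then $\lambda$ is minimal for $X$ if
and only if $(\lambda,\nu)\ge0$ for every rational cocharacter $\nu$ that lies
in a common torus with $\lambda$ and satisfies $X_2\in\lieg_{\ge0}(\nu)$. In
particular, $\lambda$ is minimal for $X$ if and only if it is minimal for
$X_2$.
\end{stmt}

\begin{proof}
For such a $\nu$ and small rational $\epsilon>0$ we have
$X\in\lieg_{\ge2}(\lambda+\epsilon\nu)$. So minimality implies
$(\lambda,\nu)\ge0$.

Conversely, assume the condition and let $X\in\lieg_{\ge2}(\mu)$. We may take
$\mu$ in a maximal torus of $P(\lambda)$. Some $u\in G_{\ge1}(\lambda)$
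conjugates this torus to one containing $\lambda$. Replacing $(X,\mu)$ by its
conjugate under $u$ changes neither $X_2$ nor $|\mu|$. Now
$\lieg_{\ge2}(\mu)$ is $\lambda$-stable, so it contains $X_2$. Hence
$X_2\in\lieg_{\ge0}(\mu-\lambda)$. This gives $(\lambda,\mu)\ge|\lambda|^2$,
and so $|\mu|\ge|\lambda|$.
\end{proof}

\section{Unipotent subgroups of order $p$}
\label{sec:orderp}

Let $c\in\{0,1\}$, and let $E\subset\Ga$ be the subgroup scheme with
$k[E]=k[a]/(a^p-ca)$. If $c=1$, a homomorphism $\iota:E\to G$ amounts to an
element $u$ with $u^p=1$. If $c=0$, it amounts to an element $X\in\lieg$ with
$X^{[p]}=0$, and $\iota$ factors through a closed subgroup exactly when $X$
lies in its Lie algebra. In both cases we say that $\lambda$ is \emph{minimal
for $\iota$} if it has least length subject to
$\iota(E)\subset G_{\ge2}(\lambda)$. This agrees with minimality for $u$ or
$X$. We write $\iota(a)\in G(k[E])$ for $\iota$ viewed as a point.

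\subsection{Extending to a curve}

Let $s$ be an indeterminate, and put $z=s^2$ and $w=z^{-1}$. Let
$\theta:k((z))\to k[E]((z))$ be the substitution $w\mapsto w+a$, that is,
$z\mapsto z/(1+az)$. Call $x\in G(k((z)))$ \emph{equivariant} if
$\theta(x)=\iota(a)x$. The element
\[
t=(w^p-cw)^{-1}\in s^{2p}\bigl(1+s\,k[[s]]\bigr)
\]
is fixed by $\theta$. So right multiplication by $G(k[t,t^{-1}])$ preserves
equivariance.

For a cocharacter $\lambda$, call $g\in G_{\ge1}(\lambda)(k[w])$
\emph{$\lambda$-bounded} if $\lambda(s)g\lambda(s)^{-1}\in G(k[[s]])$.
Equivalently, $\deg x_\beta(g)\le\frac12\langle\beta,\lambda\rangle$ for each
root $\beta$ of $G_{\ge1}(\lambda)$. The first description shows that this
property is preserved by homomorphisms of reductive groups, and that it
persists when $\lambda$ is conjugated by $P(\lambda)$.

\begin{stmt}
\label{curve}
Let $\lambda$ be a cocharacter with $\iota(E)\subset G_{\ge2}(\lambda)$. Then
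there is an equivariant $\lambda$-bounded $g\in G(k[w])$ with $g(0)=1$. In
particular $g(a)=\iota(a)$.
\end{stmt}

\begin{proof}
Put $N=G_{\ge2}(\lambda)$. The map $w\mapsto w^p-cw$ makes $\A^1$ an
$E$-torsor over $\A^1$. The $N$-torsor induced through $\iota$ is trivial,
since the base is affine and $N$ is an iterated extension of copies of $\Ga$.
A trivialization is an equivariant $g\in N(k[w])$. Multiplying on the right by
a constant, we arrange that $g(0)=1$. Setting $w=0$ then gives
$g(a)=\iota(a)$.

The multiplication of $N$ has the form
$x_\beta(uv)=x_\beta(u)+x_\beta(v)+F_\beta(u,v)$. Here $F_\beta$ is a
polynomial in coordinates $x_\gamma$ with
$\langle\gamma,\lambda\rangle<\langle\beta,\lambda\rangle$, and it is
homogeneous of weight $\langle\beta,\lambda\rangle$ when each $x_\gamma$ has
weight $\langle\gamma,\lambda\rangle$. We arrange the bound on the degree of
$g_\beta=x_\beta(g)$ by induction on $\langle\beta,\lambda\rangle$.

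Suppose that $\deg g_\beta=pj$ with $j\ge1$. We lower this degree by
multiplying $g$ on the right by the element of $U_\beta$ whose coordinate is a
suitable multiple of $(w^p-cw)^j$. This preserves equivariance and the
condition $g(0)=1$, and it changes no other coordinate of weight at most
$\langle\beta,\lambda\rangle$. So we may assume that $g_\beta=0$ or that
$m=\deg g_\beta$ is prime to $p$.

If $m=1$, the bound holds because $\langle\beta,\lambda\rangle\ge2$. If
$m\ge2$, expand both sides of
\[
g_\beta(w+a)-g_\beta(w)-g_\beta(a)=F_\beta(g(a),g(w))
\]
in the basis $a^iw^j$ with $i<p$. By induction the right side has total degree
at most $\frac12\langle\beta,\lambda\rangle$. On the left, the coefficient of
$aw^{m-1}$ is $m$ times the leading coefficient of $g_\beta$, which is
non-zero. Hence $m\le\frac12\langle\beta,\lambda\rangle$.
\end{proof}

\begin{stmt}
\label{saturation}
Let $\lambda$ be a cocharacter of $H$, let $\iota:E\to H_{\ge2}(\lambda)$ be a
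homomorphism, and let $g$ be as in \ref{curve}. Let $\psi:H\to G$ be a
homomorphism with $\hgt_G(\psi\lambda)<2p$. If
$\psi\iota(E)\subset G_{\ge i}(\nu)$ for a rational cocharacter $\nu$ of $G$
and some $i\ge0$, then $\psi g(\A^1)\subset G_{\ge i}(\nu)$.
\end{stmt}

\begin{proof}
By \S\ref{cochar}(i) and (ii), we may replace $\psi\lambda$ by a conjugate
$\lambda'$ under $P(\psi\lambda)$ and assume that $\lambda'$ and $\nu$ lie in
one maximal torus. The curve $\psi g$ is $\lambda'$-bounded, so its
coordinates in $G_{\ge1}(\lambda')$ have degree less than $p$. The subgroup
$\psi\iota(E)$ lies in the product of the root groups common to
$G_{\ge1}(\lambda')$ and $G_{\ge i}(\nu)$; for $c=0$ this is seen on Lie
algebras. Each of the other coordinates of $\psi g$ therefore vanishes on $E$.
It is thus divisible by $w^p-cw$, and so it is zero.
\end{proof}

\subsection{The height of a minimal cocharacter}

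Fix a maximal torus $T$ and a Borel subgroup containing it. By the Cartan
decomposition, each $x\in G(k((s)))$ lies in
$G(k[[s]])\,\delta(s)^{-1}\,G(k[[s]])$ for a unique dominant cocharacter
$\delta=\delta(x)$. For a dominant weight $\chi$, the matrix of $x$ on
$\nabla_G(\chi)$ has a pole of order exactly $\langle\chi,\delta(x)\rangle$.
Pole orders are subadditive, so
\begin{equation}
\label{subadd}
(\nu,\delta(xy))\le(\nu,\delta(x))+(\nu,\delta(y))
\qquad\text{for all dominant }\nu .
\end{equation}
Taking $\nu=\delta(xy)$ gives $|\delta(xy)|\le|\delta(x)|+|\delta(y)|$.

\begin{stmt}
\label{lowerbound}
If $\lambda$ is minimal for $\iota$ and $x\in G(k((z)))$ is equivariant, then
$|\delta(x)|\ge2|\lambda|$.
\end{stmt}

\begin{proof}
Write $x=b_1\mu(z)^{-1}b_2$ with $b_1,b_2\in G(k[[z]])$ and $\mu$ dominant, so
that $\delta(x)=2\mu$. Since $\theta(z)\equiv z$ modulo $z^2$, the element
$r=\theta(b_2)b_2^{-1}$ is congruent to $1$ modulo $z^2$. The equation
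$\theta(x)x^{-1}=\iota(a)$ can be rewritten as
\[
\mu(z)^{-1}r\,\mu(z)=\mu(1+az)^{-1}\,\theta(b_1)^{-1}\,\iota(a)\,b_1 .
\]
The right side has no pole, and at $z=0$ it equals
$q=b_1(0)^{-1}\iota(a)b_1(0)$. Embed $G$ in some $\GL(V)$. The component of
$\mu(z)^{-1}r\mu(z)-1$ in $\End(V)_j(\mu)$ is divisible by $z^{2-j}$. Hence
$q-1$ has no component of weight $j<2$. By \S\ref{cochar}(iii), $\iota(E)$
lies in a conjugate of $G_{\ge2}(\mu)$. Thus $|\mu|\ge|\lambda|$.
\end{proof}

\begin{stmt}
\label{height}
If a cocharacter $\lambda$ is minimal for a homomorphism $\iota:E\to G$, then
$\hgt_G(\lambda)<2p$.
\end{stmt}

\begin{proof}
We may take $\lambda$ dominant in $T$. Let $g$ be as in \ref{curve}, and write
$g=\lambda(s)^{-1}b\,\lambda(s)$ with $b\in G(k[[s]])$. Suppose that a root
$\alpha$ has $n=\langle\alpha,\lambda\rangle\ge2p$.

First let $n>2p$. The element
\[
x=g\,\alpha^\vee(t)^{-1}
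=\lambda(s)^{-1}b\cdot(\lambda-2p\alpha^\vee)(s)\cdot\alpha^\vee(s^{2p}/t)
\]
is equivariant, and $|\delta(x)|\le|\lambda|+|\lambda-2p\alpha^\vee|$. But
\[
|\lambda-2p\alpha^\vee|^2=|\lambda|^2-2p(n-2p)|\alpha^\vee|^2<|\lambda|^2 .
\]
This contradicts \ref{lowerbound}.

Now let $n=2p$, and let $f_\alpha:\SL_2\to G$ be the root homomorphism of
$\alpha$. For $m=(m_{ij})\in\SL_2(k)$ consider the equivariant element
\[
x_m=g\cdot f_\alpha\begin{pmatrix}m_{11}&m_{12}t^{-1}\\ m_{21}t&m_{22}\end{pmatrix}.
\]
As $t/s^{2p}\equiv1$ modulo $s$, we have $x_m=\lambda(s)^{-1}b_m\lambda(s)$
with $b_m\in G(k[[s]])$ and $b_m(0)=b(0)f_\alpha(m)$. Put
$\delta=\delta(x_m)$, and let $\lambda'$ be the dominant conjugate of
$-\lambda$. By \eqref{subadd} and \ref{lowerbound},
\[
|\delta|^2\le(\delta,\lambda)+(\delta,\lambda')\le2|\delta||\lambda|\le|\delta|^2 .
\]
Equality holds throughout, which forces $\delta=2\lambda=2\lambda'$.

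Choose a character $\chi$ that is a positive multiple of $\lambda^\flat$, and
put $e=\langle\chi,\lambda\rangle$. Since $\lambda=\lambda'$, both $\chi$ and
$-\chi$ are extremal weights of $\nabla_G(\chi)$. By the Cauchy--Schwarz
inequality, every other weight $\chi'$ has $|\langle\chi',\lambda\rangle|<e$.
The element $x_m$ has a pole of order $2e$ on $\nabla_G(\chi)$. Only the
matrix entry from weight $-\chi$ to weight $\chi$ can produce such a pole, so
that entry of $b(0)f_\alpha(m)$ is non-zero.

This holds for all $m$. The entry is thus a unit of $k[\SL_2]$, and hence a
non-zero constant. However, under right translation by the diagonal torus it
has weight $-\langle\chi,\alpha^\vee\rangle\ne0$. This is a contradiction.
\end{proof}

\section{Vanishing of cohomology}
\label{sec:cohomology}

In this section $\psi:H\to G$ is a homomorphism satisfying \eqref{crit}. We
let $H$ act through $\psi$ on $R=R_G$ and $Y=Y_G$. A \emph{maximal unipotent
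subgroup} of a reductive group means the unipotent radical of a Borel
subgroup.

\subsection{Unipotent stabilizers}

\begin{stmt}
\label{centralGa}
Let $U$ be a maximal unipotent subgroup of a Levi subgroup $L$ of $H$, and let
$\Gamma=U_y$ be the stabilizer of a point $y\in Y(k)$. If $\Gamma\neq1$, then
$\Gamma$ has a central subgroup isomorphic to $\Ga$.
\end{stmt}

\begin{proof}
Write $L=C_H(\zeta)$ and $U=L_{\ge1}(\nu)$ for cocharacters $\zeta$ and $\nu$
of $L$. Let $i\ge1$ be the largest integer for which
$Z=\Gamma\cap L_{\ge i}(\nu)$ is non-trivial. Commutators of $\Gamma$ with $Z$
lie in $\Gamma\cap L_{\ge i+1}(\nu)=1$, so $Z$ is central in $\Gamma$.

If $\Lie(Z)\ne0$, it contains an element $X\ne0$ with $X^{[p]}=0$. Otherwise
$Z$ is a non-trivial finite $p$-group. In either case there is an embedding
$\iota:E\to Z$. By \ref{CP} some Dynkin cocharacter $\lambda$ of $H$ is
minimal for $\iota$. Then $\hgt_H(\lambda)<2p$ by \ref{height}, and so
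$\hgt_G(\psi\lambda)<2p$ by \eqref{crit}.

Let $g$ be the curve of \ref{curve}. It is non-constant because it extends
$\iota$. Apply \ref{saturation} to the identity map of $H$. It shows that
$g(\A^1)$ lies in $P(\zeta)$, in $P(-\zeta)$ and in $H_{\ge i}(\nu)$, hence in
$L_{\ge i}(\nu)$. Now apply \ref{saturation} to $\psi$. Together with
\ref{cone}(b) and (c), it shows that the points of $g(\A^1)$ fix $y$. Thus $Z$
has positive dimension. Being unipotent, it contains a copy of $\Ga$.
\end{proof}

\begin{stmt}
\label{attract}
Let $L$ be a reductive group and $\varepsilon:\Ga\to L$ a non-trivial
homomorphism. There is a non-central cocharacter $\mu$ of $L$ such that
$V^{\Ga}\subset V_{\ge0}(\mu)$ for every $L$-module $V$. Moreover the
centralizer of $\varepsilon(\Ga)$ in $L$ is contained in $P(\mu)$.
\end{stmt}

\begin{proof}
The image of $\varepsilon$ lies in the derived group $L'$. Write
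$\varepsilon(z^{-1})=b_1\mu_0(z)b_2$ with $b_1,b_2\in L'(k[[z]])$ and $\mu_0$
a cocharacter of $L'$. Since $\varepsilon(z^{-1})$ has a pole, $\mu_0$ is
non-trivial, hence non-central. If $v\in V^{\Ga}$, then
$\mu_0(z)b_2v=b_1^{-1}v$ has no pole. It follows that
$b_2(0)v\in V_{\ge0}(\mu_0)$. So $\mu=b_2(0)^{-1}\mu_0b_2(0)$ has the first
property.

Let $V$ be a faithful module. For any $k$-algebra $S$, the $S$-points of the
centralizer lie in
$\End(V)^{\Ga}\otimes S\subset\End(V)_{\ge0}(\mu)\otimes S$. The second
property now follows from \S\ref{cochar}(iii).
\end{proof}

A homomorphism $\pi:\Gamma\to H$ and a point $y\in Y(k)$ fixed by $\Gamma$
determine a ring homomorphism
\[
r_{\pi,y}:H^*(H,R)\to H^*(\Gamma,k),
\]
given by pull-back and evaluation at $y$. Inner automorphisms act trivially on
cohomology, so $r_{\pi,y}$ is unchanged when the pair $(\pi,y)$ is conjugated
by an element of $H(k)$.

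\begin{stmt}
\label{restrictzero}
In the situation of \ref{centralGa}, let $\pi:\Gamma\to H$ be the inclusion.
Then $r_{\pi,y}$ vanishes in positive degrees.
\end{stmt}

\begin{proof}
We use induction on $\dim L$. The claim is clear if $\Gamma=1$. Otherwise
apply \ref{attract} to the central subgroup given by \ref{centralGa}. We obtain
a non-central cocharacter $\mu$ of $L$ with $\Gamma\subset L_{\ge0}(\mu)$.
Embedding $Y$ equivariantly in an $H$-module, we see also that
$\lim_{\xi\to0}\mu(\xi)y$ exists. So the family
\[
\pi_\xi=\mu(\xi)\,\pi\,\mu(\xi)^{-1},\qquad y_\xi=\mu(\xi)y
\]
extends over $\A^1=\Spec k[\xi]$, and $\pi_\xi(\Gamma)$ fixes $y_\xi$ over
$k[\xi]$.

Pull back a Hochschild cocycle for a class $\omega\in H^n(H,R)$ along this
family. The result is an element of $H^n(\Gamma,k)\otimes k[\xi]$ whose value
at each $\xi\in k$ is $r_{\pi_\xi,y_\xi}(\omega)$. This value is constant for
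$\xi\ne0$, hence for all $\xi$. Thus $r_{\pi,y}=r_{\pi_0,y_0}$.

The group $U\cap L_{\ge0}(\mu)$ is smooth and connected. Indeed, after
conjugating $\mu$ within $L_{\ge0}(\mu)$ we may assume that it normalizes $U$,
and then \cite[Prop.~2.1.8]{CGP} applies. The image of this group in the
proper Levi subgroup $C_L(\mu)$ therefore lies in a maximal unipotent subgroup
$U'$ of $C_L(\mu)$. Hence $\pi_0$ factors through $U'_{y_0}$. By induction,
$r_{\pi_0,y_0}$ vanishes in positive degrees.
\end{proof}

\subsection{A bound on the cohomological degree}

\begin{stmt}
\label{nilpotent}
Every class $\omega\in H^n(H,R)$ with $n>0$ is nilpotent.
\end{stmt}

\begin{proof}
Suppose that $\omega$ is not nilpotent. Let $B=TU$ be a Borel subgroup of $H$.
We have $H^*(H,R)=H^*(B,R)=H^*(U,R)^T$ by \cite[II.4.7 and I.6.9]{JRAG}, so
$\omega$ is not nilpotent in $H^*(U,R)$. Choose a $U$-stable ideal $I$ maximal
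such that $\omega$ is not nilpotent in $H^*(U,R/I)$, and put $S=R/I$. For every
non-zero $U$-stable ideal $J$ of $S$, some power of $\omega$ then comes from
$H^*(U,J)$. Hence no two such ideals have product zero. The nilradical and the
minimal primes of $S$ are $U$-stable, since $U$ is smooth and connected. It
follows that $S$ is a domain.

Let $0\ne f\in S^U$. Some power of $\omega$ comes from
$H^*(U,fS)$, and so is divisible by $f$ in $H^*(U,S)$. Therefore $f$
annihilates no power of $\omega$. Let $\Omega$ be an algebraic closure of the
fraction field of $S^U$, and put $S'=S\otimes_{S^U}\Omega$. By flatness,
\[
H^*(U_\Omega,S')=H^*(U,S)\otimes_{S^U}\Omega ,
\]
and $\omega$ is not nilpotent in this ring.

In degree $0$ the formula says that the invariants of $S'$ are $\Omega$. As
$U_\Omega$ is unipotent, each non-zero stable ideal of $S'$ contains a
non-zero invariant, and so equals $S'$. Apply this to the radical ideal of a
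closed orbit. We find that $\Spec S'$ is reduced and consists of a single
orbit $U_\Omega/\Gamma$, where $\Gamma$ is the stabilizer of a point
$y\in Y(\Omega)$. This quotient is affine. By Shapiro's lemma
\cite[I.4.6 and I.5.13]{JRAG}, restriction and evaluation at $y$ give an
isomorphism $H^*(U_\Omega,S')\simeq H^*(\Gamma,\Omega)$. So $\omega$ has
non-zero image in $H^n(\Gamma,\Omega)$. This contradicts \ref{restrictzero},
applied over $\Omega$ with $L=H_\Omega$.
\end{proof}

\begin{stmt}
\label{bounded}
There is an $N$ such that $H^n(H,M)=0$ for all $n\ge N$ and all finite
dimensional $G$-modules $M$ with a good filtration.
\end{stmt}

\begin{proof}
By \cite[Theorem 1.1]{TvdK}, the cohomology of a reductive group with
coefficients in a finitely generated commutative algebra is a finitely
generated algebra. So the graded commutative algebra $H^*(H,R)$ has finitely
many homogeneous generators. Those of positive degree are nilpotent by
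\ref{nilpotent}. Hence $H^n(H,R)=0$ for $n\ge N$, say. Each $\nabla_G(\eta)$
is a direct summand of $R$, and the claim follows by induction on the length
of a good filtration.
\end{proof}

\section{Main results}
\label{sec:main}

\subsection{The criterion}

\begin{theorem}
\label{main}
Let $\phi:H\to G$ be a homomorphism of connected reductive groups over an
algebraically closed field of characteristic $p>0$. The following are
equivalent.
\begin{enumerate}[(a)]
\item $\phi$ is Donkin.
\item Whenever a cocharacter $\lambda$ of $H$ is minimal for an element
$X\in\lieh_2(\lambda)$ with $X^{[p]}=0$, the cocharacter $\phi\lambda$ is
minimal for $d\phi(X)$.
\item $\hgt_G(\phi\lambda)<2p$ for every Dynkin cocharacter $\lambda$ of $H$
with $\hgt_H(\lambda)<2p$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{(c) implies (a).} Let $\psi=(\phi,\phi\sigma):H\to G\times G$. If
$\lambda$ is a Dynkin cocharacter of $H$, then $\sigma\lambda$ is conjugate to
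$-\lambda$, hence to $\lambda$. So $\psi$ satisfies \eqref{crit}. Let
$\mathcal C$ be the class of pull-backs under $\psi$ of finite dimensional
$(G\times G)$-modules with a good filtration. Twisting by $\sigma$ corresponds
to exchanging the two factors of $G\times G$, so it preserves $\mathcal C$.
By Mathieu's theorem, $\mathcal C$ is closed under tensor products. Now
\ref{bounded} and \ref{doubling} show that each module in $\mathcal C$ has a
good filtration. These modules include the pull-backs under $\phi$ of all the
$\nabla_G(\eta)$.

\medskip
\emph{(b) implies (c).} Let $\lambda$ be Dynkin with $\hgt_H(\lambda)<2p$. By
\ref{CP} and \ref{KN}, it is minimal for some $X\in\lieh_2(\lambda)$. We have
$X^{[p]}\in\lieh_{2p}(\lambda)=0$. So $\phi\lambda$ is minimal for $d\phi(X)$,
and $d\phi(X)^{[p]}=0$. Now apply \ref{height}.

\medskip
\emph{(a) implies (b).} Let $\lambda$ and $X$ be as in (b). For an $H$-module
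$M$ put
\[
Q(M)=\ker(X|_M)\,/\,X^{p-1}M ,
\]
graded by the weights of $\lambda$. Since $X^p=0$ on $M$, the functor $Q$
takes a short exact sequence to a sequence that is exact in the middle. We
first show that the weights of $Q(R_H)$ are bounded above.

The element $X$ acts on $R_H$ as a derivation. Its kernel contains all $p$-th
powers, so it is a finitely generated algebra over which $R_H$ is finite. The
subspace $X^{p-1}R_H$ is an ideal of this kernel. Thus $Q(R_H)$ is a finitely
generated graded algebra, and each of its $k$-points comes from a point
$y\in Y_H(k)$ at which $X^{p-1}R_H$ vanishes. For $f\in R_H$ with $f(y)=0$ we
have
\[
0=\bigl(X^{p-1}(f^{p-1})\bigr)(y)=(p-1)!\,(Xf)(y)^{p-1}.
\]
Therefore $Xy_\eta=0$ for all $\eta$.

Suppose that $y_\eta\ne0$, and let $v$ be its non-zero component of lowest
$\lambda$-weight. Then $v\in C_\eta$, since $C_\eta$ is a closed stable cone.
Also $Xv=0$, since $X$ is homogeneous. By \ref{cone}(b), the stabilizer of
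$kv$ is $P(\nu)$, where $\nu$ lies in a torus containing $\lambda$ and $v$ has
weight $\nu^\flat$. We have $X\in\lieh_{\ge0}(\nu)$, so \ref{KN} gives
$\langle\nu^\flat,\lambda\rangle\ge0$. Thus $y_\eta$ has no component of
negative $\lambda$-weight. Equivalently, all functions of positive weight
vanish at $y$.

It follows that the homogeneous elements of positive weight in $Q(R_H)$ are
nilpotent. By finite generation, the weights of $Q(R_H)$ are at most some
number $N$. The same bound holds for each summand $Q(\nabla_H(\eta))$, and
hence for $Q(M)$ whenever $M$ is finite dimensional and has a good filtration.
By (a) it holds for all the $Q(\nabla_G(\eta))$.

Suppose now that $\phi\lambda$ is not minimal for $X'=d\phi(X)$. By \ref{KN}
there is a $\nu$, in a maximal torus containing $\phi\lambda$, with
$X'\in\lieg_{\ge0}(\nu)$ and $(\phi\lambda,\nu)<0$. Scale $\nu$ so that
$\chi=\nu^\flat$ is a character. Let $\eta$ be the dominant conjugate of
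$-\chi$, and let $0\ne f\in\nabla_G(\eta)$ have weight $-\chi$. The
$\lambda$-weight $m=-(\phi\lambda,\nu)$ of $f$ is positive.

For $j\ge1$, the power $f^j$ spans the $(-j\chi)$-weight space of
$\nabla_G(j\eta)$. Let $v_j\in\nabla_G(j\eta)^*$ be the vector of weight
$j\chi$ with $v_j(f^j)=1$. The line $kv_j$ is stable under $P(\nu)$, so
$Xv_j\in kv_j$. As $X$ raises $\lambda$-weights by $2$, we get $Xv_j=0$. Hence
$f^j$ is not in the image of $X$. When $p$ divides $j$ we also have $Xf^j=0$,
so $f^j$ gives a non-zero element of weight $jm$ in $Q(\nabla_G(j\eta))$. For
large $j$ this contradicts the bound $N$.
\end{proof}

By duality, a Donkin homomorphism also preserves Weyl filtrations of finite
dimensional modules. It therefore takes tilting modules to tilting modules.

\subsection{$\SL_2$-subgroups}

Let $\phi:\SL_2\to G$ be a homomorphism. Write $\lambda$ for its restriction
to the diagonal torus, and put $X=d\phi(X_0)$, where
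$X_0=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. In good
characteristic, $\phi$ is called \emph{optimal} if $\lambda$ is associated
with $X$ \cite{mcninch-optimal}, and its image is then an \emph{optimal
$\SL_2$-subgroup}. We use the following theorem of Premet \cite{premet} and
McNinch \cite[Theorem 21]{mcninch-rat}: if $p$ is good for $G$ and
$0\ne X\in\lieg_2(\lambda)$, then $\lambda$ is associated with $X$ if and only
if it is minimal for $X$. Both properties are unaffected by central isogenies.

\begin{theorem}
\label{sl2}
Let $G$ be a connected reductive group and $\phi:\SL_2\to G$ a non-trivial
homomorphism.
\begin{enumerate}[(a)]
\item For any $p$, the homomorphism $\phi$ is Donkin if and only if all its
weights on $\lieg$ are less than $2p$.
\item If $p$ is good for $G$, then $\phi$ is Donkin if and only if it is
optimal. In particular, every optimal $\SL_2$-subgroup of $G$ is a good
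filtration subgroup.
\end{enumerate}
\end{theorem}

\begin{proof}
Up to conjugacy, the only non-zero Dynkin cocharacter of $\SL_2$ is the
coroot. It has height $2<2p$, so (a) is a case of Theorem \ref{main}.

The coroot is minimal for $X_0$. If $\phi$ is Donkin, then $\lambda$ is
minimal for $X$ by Theorem \ref{main}. Since $\lambda\ne0$ we have $X\ne0$, and
so $\phi$ is optimal. Conversely, let $\phi$ be optimal. Then $X\ne0$, since
only the trivial cocharacter is associated with $0$. So $\lambda$ is minimal
for $X$, and $\hgt_G(\lambda)<2p$ by \ref{height}. Thus $\phi$ is Donkin.
Finally, $X$ is a root vector of the image $S$ of $\phi$, and it has
$\lambda$-weight $2$. So $\lambda$ is a coroot of $S$, and the inclusion
$S\subset G$ satisfies \eqref{crit}.
\end{proof}

\begin{remark}
\normalfont
Seitz \cite{seitz} singled out the subgroups of type $A_1$ whose weights on
$\lieg$ are at most $2p-2$. For bad primes the weight $2p-1$ has to be allowed
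in (a). For example, a short root $\SL_2$ in $G_2$ has height $3$, and it is a
good filtration subgroup also when $p=2$.
\end{remark}

\subsection{The principal cocharacter}

Let $h$ be the largest Coxeter number of a simple factor of $H$, and let
$2\rho^\vee$ be the sum of the positive coroots of $H$.

\begin{theorem}
\label{principal}
A homomorphism $\phi:H\to G$ is Donkin if $\hgt_G(\phi(2\rho^\vee))<2p$. When
$p\ge h$, this condition is also necessary.
\end{theorem}

\begin{proof}
Let $\lambda$ be a dominant Dynkin cocharacter of $H$. Then
$2\rho^\vee-\lambda$ is dominant and lies in the coroot lattice, so it is a
non-negative combination of simple coroots. We have
$\hgt_G(\phi\lambda)=\langle\chi,\lambda\rangle$ for some dominant weight
$\chi$ of the $H$-module $\lieg$. Hence
\[
\hgt_G(\phi\lambda)\le\langle\chi,2\rho^\vee\rangle\le\hgt_G(\phi(2\rho^\vee)),
\]
and the first assertion follows from Theorem \ref{main}. For the second, note
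that $2\rho^\vee$ is Dynkin and has height $2h-2$.
\end{proof}

\begin{remark}
\normalfont
Let $H\subset\SL(V)$, and let $n(V)$ be the largest weight of $2\rho^\vee$ on
$V$; this is the invariant used by Serre \cite{serre}. The condition of the
theorem reads $n(V)<p$. It therefore implies that all exterior powers of $V$
are tilting $H$-modules and that all symmetric powers have good filtrations.
Conversely, if $p\ge h$ and the exterior powers have good filtrations, then
$(\SL(V),H)$ is a Donkin pair by \cite[3.2.6]{HM}, and so $n(V)<p$. For
instance, a $27$-dimensional minuscule module for $E_6$ has $n(V)=16$. Its
exterior algebra is tilting for $p\ge17$, but not for $p=13$.
\end{remark}

\subsection{Centralizers}

A closed subgroup $\Theta\subset G$ is \emph{$G$-completely reducible} if,
whenever it lies in a parabolic subgroup, it lies in a Levi factor of that
subgroup \cite{serre}. In the next theorem, fixed point groups carry their
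reduced structure.

\begin{theorem}
\label{centralizers}
Let $\Theta$ be either a $G$-completely reducible subgroup of $G$, acting by
conjugation, or a finite group of automorphisms of $G$ of order prime to $p$.
Then $H=(G^\Theta)^\circ$ is a good filtration subgroup of $G$.
\end{theorem}

\begin{proof}
The group $H$ is reductive, by \cite[Prop.~3.12]{BMR} in the first case and
\cite[Theorem 2.1]{PY} in the second. In both cases every $\Theta$-stable
parabolic subgroup $P$ has a $\Theta$-stable Levi factor. In the first case
this is the definition, since $P$ is its own normalizer. In the second, the
Levi factors form a torsor under $R_u(P)(k)$. This is a nilpotent group of
$p$-power exponent, so $H^1(\Theta,R_u(P)(k))$ is trivial and $\Theta$ has a
fixed point.

We check condition (b) of Theorem \ref{main}, measuring the length of
cocharacters of $H$ in $G$. Let $\lambda$ be minimal in $H$ for
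$X\in\lieh_2(\lambda)$. The group $\Theta$ fixes $X$. Since minimality does
not depend on the form, $\Theta$ permutes the cocharacters that are minimal
for $X$ in $G$. So it stabilizes their parabolic subgroup, and also one of its
Levi factors. By \ref{kempf} it fixes one of these cocharacters, say $\mu$.
Then $\mu$ is a cocharacter of $H$ with $X\in\lieh_{\ge2}(\mu)$, and so
$|\lambda|\le|\mu|$. Thus $\lambda$ is minimal for $X$ in $G$.
\end{proof}

\subsection{Subsystem subgroups}

Let $\Phi$ be the root system of $G$ with respect to $T$, and let
$\Psi\subset\Phi$ be a closed subsystem. Then $\Phi\cap\Z\Psi=\Psi$
\cite[VI.1.7, Prop.~23]{bourbaki}. Let $G_\Psi$ be the reductive subgroup
generated by $T$ and the root groups $U_\beta$ with $\beta\in\Psi$. Its derived
group is the \emph{subsystem subgroup} of type $\Psi$. These two groups have
the same Dynkin cocharacters, so one is a good filtration subgroup exactly when
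the other is.

\begin{theorem}
\label{subsystem}
The pair $(G,G_\Psi)$ is a Donkin pair if and only if
$\Z\Phi^\vee/\Z\Psi^\vee$ has no $p$-torsion.
\end{theorem}

\begin{proof}
Condition \eqref{crit} depends only on $\Psi\subset\Phi$, so we may take $G$
semisimple and simply connected. Put $H=G_\Psi$ and
$\Lambda=\Z\Phi^\vee/\Z\Psi^\vee$.

Suppose that $(G,H)$ is a Donkin pair. As $G$ is simply connected, $\lieg$ is
the direct sum of the Weyl modules whose highest weights are the highest roots
of the components of $\Phi$. So $\lieg$ has a Weyl filtration as an
$H$-module. The submodule $\lieh$ is the sum of the weight spaces with weights
in $\Z\Psi$. It is therefore a direct summand, and it has a Weyl filtration
too. By its character, the trivial module occurs in this filtration
$\operatorname{rank}\Lambda$ times. Hence
$\dim\Hom_H(\lieh,k)=\operatorname{rank}\Lambda$. On the other hand, the root
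vectors and coroots of $\Psi$ span the image in $\lieh$ of the Lie algebra of
the simply connected cover of the derived group of $H$. This is a submodule,
and the quotient is the trivial module $\Lambda\otimes k$. So
$\dim\Lambda\otimes k\le\operatorname{rank}\Lambda$, which means that
$\Lambda$ has no $p$-torsion.

Conversely, suppose that $\Lambda$ has no $p$-torsion. Let
$\Theta\subset T(k)$ be the common kernel of the roots in $\Psi$. It is
linearly reductive, hence $G$-completely reducible \cite[Lemma 2.6]{BMR}. Its
connected centralizer is $H'=G_{\Psi'}$, where $\Psi'=\Phi\cap\Z[1/p]\Psi$. By
Theorem \ref{centralizers}, $(G,H')$ is a Donkin pair. It remains to treat
$(H',H)$.

The group $\Z\Psi'^\vee/\Z\Psi^\vee$ is a finite subgroup of $\Lambda$, so its
order $m$ is prime to $p$. Identify each component of $\Psi'$ with its dual in
such a way that $\beta^\vee=\beta$ for its long roots; in a simply laced
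component all roots count as long. Then each coroot is an integer multiple of
the corresponding root, so $\Z\Psi^\vee\subset\Z\Psi$. A long root
$\beta\in\Psi'$ therefore satisfies $m\beta\in\Z\Psi$. It also satisfies
$p^j\beta\in\Z\Psi$ for some $j$. Hence $\beta\in\Phi\cap\Z\Psi=\Psi$. The
height of a cocharacter is attained on a long root, so $\hgt_{H'}$ and
$\hgt_H$ agree on $X_*(T)$. Thus the inclusion $H\subset H'$ satisfies
\eqref{crit}.
\end{proof}

\begin{remark}
\normalfont
Suppose that $\Psi$ is obtained by deleting the node $\alpha_i$ from the
extended Dynkin diagram. Then $\Z\Phi^\vee/\Z\Psi^\vee$ is cyclic, and its
order is the coefficient of $\alpha_i^\vee$ in the coroot of the highest root.
For the pairs listed in \cite[Theorem 4.3.3]{HM}, the exact conditions are as
follows.
\begin{center}
\begin{tabular}[t]{|c|c|c|}
\hline
$G$ & $\Psi$ & condition\\
\hline
$G_2$ & $A_2$ & none\\
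$F_4$ & $A_2\times A_2$ & $p\ne3$\\
$F_4$ & $A_3\times A_1$ & $p\ne2$\\
$E_6$ & $A_2\times A_2\times A_2$ & $p\ne3$\\
$E_7$ & $A_5\times A_2$ & $p\ne3$\\
\hline
\end{tabular}
\qquad
\begin{tabular}[t]{|c|c|c|}
\hline
$G$ & $\Psi$ & condition\\
\hline
$E_8$ & $A_8$ & $p\ne3$\\
$E_8$ & $A_1\times A_2\times A_5$ & $p\ne2,3$\\
$E_8$ & $A_4\times A_4$ & $p\ne5$\\
$E_8$ & $D_5\times A_3$ & $p\ne2$\\
$E_8$ & $E_6\times A_2$ & $p\ne3$\\
$E_8$ & $A_1\times A_7$ & $p\ne2$\\
\hline
\end{tabular}
\end{center}
Sufficiency in good characteristic also follows from the result of Fargues and
Scholze. For the pair $(E_7,A_5\times A_2)$, the statement in the arXiv
version of \cite{HM} allows $p=3$. The first half of the proof above shows that
this prime must be excluded.
\end{remark}

\end{document}
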